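\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb}
\newtheorem{lemma}{Lemma}[subsection]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{definition}[lemma]{Definition}
\renewcommand\thelemma{\arabic{lemma}}
\newcommand\dem{\noindent{\it Proof.}\ }
\newcommand\fin{\hfill$\square$\medskip}
\newcommand\step[1]{\smallskip\noindent{\em #1.}}
\newcommand\ZZ{{\mathbb Z}}\newcommand\FF{{\mathbb F}}\newcommand\bA{{\mathbb A}}
\newcommand\TT{{\mathbb T}}\newcommand\Ql{\overline{\mathbb Q}_\ell}
\newcommand\cF{{\mathcal F}}\newcommand\cL{{\mathcal L}}\newcommand\cO{{\mathcal O}}
\newcommand\cU{{\mathcal U}}\newcommand\cY{{\mathcal Y}}\newcommand\cX{{\mathcal X}}
\newcommand\cE{{\mathcal E}}\newcommand\cG{{\mathcal G}}\newcommand\cK{{\mathcal K}}
\newcommand\cC{{\mathcal C}}\newcommand\fg{{\mathfrak g}}\newcommand\fm{{\mathfrak m}}
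\newcommand\hG{{\hat G}}\newcommand\RG{{\rm R}\Gamma}
\newcommand\Bun{{\rm Bun}}\newcommand\Wh{{\rm Wh}}\newcommand\Tr{{\rm Tr}}
\newcommand\ex{{\rm ex}}\newcommand\ad{{\rm ad}}\newcommand\Gal{{\rm Gal}}
\newcommand\Hom{{\rm Hom}}\newcommand\Aut{{\rm Aut}}

\begin{document}
\title{Ramified base change identities and multiplicity one over function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{Introduction}

Let $F$ be a global field of characteristic $p$, $G$ a split semisimple group of adjoint type and $\hG$ its dual group over $\Ql$. V.~Lafforgue \cite{VL} has decomposed the cusp forms on $G(F)\backslash G(\bA)$ into representations $H_\sigma$ of $G(\bA)$, indexed by the semisimple parameters $\sigma:\Gal(F^{sep}/F)\to\hG$. Suppose that $\sigma$ is elliptic, that is, contained in no proper parabolic subgroup. Its centralizer $S_\sigma$ is then finite. Let $m(\sigma)$ be the number of irreducible summands of $H_\sigma$ that are generic at every place, counted with multiplicity. The conjectures of Langlands and Arthur predict
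$$m(\sigma)=1.$$
So $\sigma$ should be automorphic, it should determine one generic representation, and this representation should occur once.

For ${\rm PGL}_n$ this is the correspondence of Drinfeld and L.~Lafforgue \cite{LL}. For general $G$, everywhere unramified forms are now described by the geometric Langlands equivalence, thanks to Gaitsgory and Raskin \cite{GR}, completed by \cite{O1}; see \cite{GLR}. Before that, potential automorphy was known for unramified parameters with Zariski dense image \cite{BHKT}. In the presence of ramification, eigensheaves have been constructed for certain dense parameters with unipotent monodromy \cite{O2}. Beuzart-Plessis, Harris and Thorne \cite{BPHT} have proposed an induction by cyclic base change, conditional on a stable twisted trace formula.

We prove the formula with ramification, and with no assumption that the image of $\sigma$ is large. Call two parameters {\em twins} if their semisimple Frobenius classes agree almost everywhere. Let $e(\sigma)$ be the product of the orders of $S_{\sigma'}/Z(\hG)$ over the twins $\sigma'$ of $\sigma$. Thus $e(\sigma)=1$ means that the Frobenius classes of $\sigma$ do not come from a proper endoscopic group.

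\medskip\noindent{\bf Theorem.} {\em Assume that $p$ exceeds twice the Coxeter number of each simple factor of $G$. Let $\sigma$ be elliptic. Suppose that at each place $v$, inertia acts unipotently over some finite Galois extension of $F_v$ of degree prime to $e(\sigma)$. Then $m(\sigma)=1$, and the generic summand of $H_\sigma$ is globally generic.}

\medskip
The local hypothesis is automatic in two cases. The first is that of non-endoscopic parameters, with arbitrary wild ramification and arbitrary image, finite images included. The second is that of Iwahori level, where inertia is already unipotent; there all elliptic parameters are allowed, endoscopic or not.

Our starting point is the paper of Ng\^o \cite{Ng}. He obtains a base change identity for division algebras by comparing two counts directly, and suggests that such comparisons should exist for other groups. We establish one for $G$ and for cyclic extensions that may be wildly ramified; it requires no stabilization. A second count, mod $\ell$, removes unipotent monodromy. It is a polynomial in a ramification index $n$. The unramified theory evaluates it at powers of $\ell$, and its value at $n=-1$ is the number of generic forms.

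These counts only give sums of multiplicities over finite sets of parameters. To separate the terms we first prove that $m(\sigma)\geq1$ for every elliptic $\sigma$. This inequality takes the place of Taylor--Wiles patching, and is the reason why the image may be small. We take a cover of the curve that kills the ramification, let it degenerate to a split cover, and show that the Whittaker coefficient of an eigensheaf survives in the nearby cycles. The use of nearby cycles comes from \cite{GR}, and the microlocal view of the Whittaker coefficient from Nadler--Taylor and F\ae rgeman--Raskin \cite{NT}.

We do not reach the whole conjecture. For an endoscopic parameter that violates the local hypothesis we obtain only $m(\sigma)\geq1$. We say nothing about non-generic representations.

Chapter 1 proves the specialization theorem, and chapter 2 deduces the lower bound. Chapter 3 contains the base change identity. Chapter 4 treats unipotent monodromy. The theorem is proved in chapter 5, where we also apply it to the cohomology of shtukas.

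\section*{Notation}

Let $X$ be the smooth projective curve over $\FF_q$ with function field $F$. Let $B=TN$ be a Borel subgroup, $W$ the Weyl group, $r$ the rank, and $\fg=\bigoplus\fg_i$ the grading given by the cocharacter $\rho^\vee$. Let $f\in\fg^*$ be the sum of the coordinates on the simple root spaces. The hypothesis on $p$ is in force throughout. It implies that $p\nmid|W|$, that Kostant's slice theorem holds, and that the Killing form is nondegenerate on $\fg$ and on the centre of every Levi subalgebra. It also implies the hypotheses of \cite{AGKRRV,GR,O1}. We identify $\fg$ with $\fg^*$, and write $\cL(a)$ for the Artin--Schreier sheaf of a function $a$.

Parameters are continuous and almost everywhere unramified. Elliptic parameters are pure of weight zero \cite{LL}. The monodromy group $H\subset\hG$ of $\sigma$ is the Zariski closure of its image. By Chebotarev's theorem, the twins of $\sigma$ are the $\iota\circ\sigma$, where $\iota:H\to\hG$ runs through the finitely many conjugacy classes of embeddings that preserve semisimple classes. So $e(\sigma)$ depends only on $H$. Put
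$$\ex(\sigma)=\sum_{\sigma'\ {\rm twin\ of}\ \sigma}(m(\sigma')-1).$$
The sum of the $H_{\sigma'}$ is a Hecke eigenspace. Hence $\ex(\sigma)$ is unchanged by twisting $\sigma$ by a character with values in $Z(\hG)$.

We shall use the following known facts.

\smallskip\noindent{\bf (A)} At fixed level, the compactly supported automorphic functions, with rational or integral $\ell$-adic coefficients, form a finitely generated module over the spherical Hecke algebra at any unramified place. Their eigensystems come from parameters of the Weil group \cite{Xu}. By taking constant terms, the eigensystems of the quotient by the cusp forms come from proper Levi subgroups. Let $\TT$ be the spherical Hecke algebra at a nonempty set of unramified places, and $\fm$ a maximal ideal to which only elliptic parameters belong. It follows that the localization at $\fm$ is a finite free module of cusp forms, and that some element of $\TT$ is the projector onto it.

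\smallskip\noindent{\bf (B)} If $\pi\subset H_\sigma$, the semisimple parameter of $\pi_v$ is that of $\sigma$ at $v$ \cite{GL}. A generic representation with unramified semisimple parameter has an Iwahori-fixed vector. Indeed, by \cite[\S1.1]{CF} and \cite{LH}, its cuspidal support has depth zero and comes from a unipotent cuspidal representation of a finite group. That representation is generic \cite{DR}, hence Steinberg, which forces the Levi subgroup to be $T$. Moreover, the unitary unramified principal series of an adjoint group are irreducible. So where an elliptic $\sigma$ is unramified, $\pi_v$ is generic if and only if it is spherical, if and only if it has an Iwahori-fixed vector.

\smallskip\noindent{\bf (C)} If $\sigma$ is elliptic and everywhere unramified, the everywhere spherical vectors of $H_\sigma$ form a space of dimension at most one \cite[Corollary 1.5.6]{GR}, \cite{GLR}.

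\section{Whittaker coefficients and nearby cycles}

\subsection{Eigensheaves on singular curves}

In chapters 1 and 2, an {\em admissible curve} is a geometrically reduced and connected projective Gorenstein curve with ample dualizing sheaf $\omega$. Let $Y$ be such a curve over an algebraically closed field $k$ of characteristic $p$. Let $\sigma$ be a $\hG$-local system on a dense smooth open set $U$. An {\em eigensheaf} is a complex $\cF$ on $\Bun_G(Y)$, bounded and constructible on quasi-compact open substacks, with isomorphisms
$${\rm H}_{I,V}(\cF)\simeq\cF\boxtimes V_\sigma\quad\mbox{on }\Bun_G(Y)\times U^I.$$
Here ${\rm H}_{I,V}$ is the Hecke functor of a representation $V$ of $\hG^I$. The isomorphisms are functorial in $V$ and compatible with fusion and composition.

Let $E_0$ be the $T$-bundle $\rho^\vee(\omega)$. Since $H^1(\omega^i)=0$ for $i\geq2$, the $B$-bundles inducing $E_0$ are classified by $M^+=H^1(\omega)\otimes\fg_1=\fg_1$. The Whittaker coefficient is
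$$\Wh(\cF)=\RG_c(M^+,\cF\otimes\cL(f)).$$

\begin{definition}
Let $\alpha$ be an automorphism of $k$, and suppose that $(Y,U,\sigma)$ is $\alpha$-equivariant. We call it {\em realized} if it has an $\alpha$-equivariant eigensheaf $\cF$ with $\Wh(\cF)$ of total dimension one.
\end{definition}

\begin{proposition}
If $U=Y$ is smooth and $\sigma$ is irreducible, then $(Y,U,\sigma)$ is realized.
\end{proposition}

\dem By \cite[\S1]{GR} and \cite{O1}, there is an equivalence between ${\rm Shv}_{\rm Nilp}(\Bun_G)$ and ${\rm IndCoh}_{\rm Nilp}$ of the stack of restricted local systems. It is linear for the spectral action and takes the Whittaker functional to global sections. Its compact objects are constructible. The point $\sigma$ is smooth with finite stabilizer. Hence the eigenobjects for $\sigma$ form a category equivalent to complexes of vector spaces. Its generator corresponds to a skyscraper, so is constructible, and the Whittaker functional sends it to a line. The automorphism $\alpha$ takes the generator to a shift of itself, and the shift is zero by boundedness.

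The functional of \cite{GR} is dual to $\Wh$ of the Verdier dual, up to shift. Duality changes the eigenvalue by the Chevalley involution, so we apply the above to the transform of $\sigma$. \fin

Let $C$ be a complete algebraically closed valued field of characteristic $p$, with valuation ring $O$ and residue field $k$. Let $\cY$ be a flat projective family of admissible curves over $O$. Let $\sigma$ be a local system on a smooth open set $\cU\subset\cY$, dense in both fibres. We write $\Psi$ for nearby cycles, and $\Bun$ for the smooth stack $\Bun_G(\cY/O)$.

\begin{theorem}
If $\cF$ is an eigensheaf on the generic fibre, then $\Psi\cF$ is an eigensheaf on the special fibre and $\Wh(\Psi\cF)\simeq\Wh(\cF)$. In particular, if the family is equivariant for an automorphism of $O$ and its generic fibre is realized, then so is its special fibre.
\end{theorem}

The Hecke correspondences over $\cU^I$ are proper and the Satake sheaves are universally locally acyclic. So $\Psi$ commutes with the Hecke functors, compatibly with fusion and composition, as in \cite{GR}. This gives the first assertion. The next two sections prove the assertion on $\Wh$. It is insensitive to extension of $C$, so we assume $|C^\times|={\mathbb R}_{>0}$.

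We use Berkovich's \'etale cohomology \cite{Be}. For a closed subscheme $Z$ of the special fibre of a smooth $O$-scheme, with tube $]Z[$, and a constructible torsion complex $A$, one has
\begin{equation}\label{tube}
\RG(Z,\Psi A)=\RG(\,]Z[\,,A).
\end{equation}
This is in \cite{Be} when $Z$ is the whole fibre, or for discrete valuations. The general case is the Verdier dual of the localization triangle for the complement of $Z$, because specialization commutes with duality \cite{GW}.

\subsection{A vanishing lemma}

Let $M\to\Bun$ be a smooth map from a scheme with a section $0$, and let $0<|s|<1$. Dilating $M$ at $0$ means dividing the local coordinates by $s$. The special fibre of the dilatation is the tangent space $V$. Let $\Psi_s\cF$ be the nearby cycles of $\cF$ on it. Let $E$ be the reduction of the bundle at $0$. A Higgs field $\xi$ on $E$ is a linear form on $V$.

\begin{proposition}
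If $\xi$ is not nilpotent, then $\RG(V,\Psi_s\cF\otimes\cL(\xi))=0$.
\end{proposition}

\dem A smooth map of charts induces a smooth map of dilatations, which is a linear surjection on special fibres. So the assertion does not depend on the chart.

\step{Step 1: a Hecke modification} We choose it as in the proof of the nilpotence theorem of \cite{AGKRRV}. Take $x\in\cU(k)$ with $\xi(x)$ not nilpotent, and a coordinate $t$ at $x$. Let $\mathfrak l$ be the centralizer of the semisimple part of $\xi(x)$. In a suitable trivialization, $\xi\in{\mathfrak l}[[t]]dt$. The Killing form is nondegenerate on the centre of $\mathfrak l$. So there is a cocharacter $\lambda$ with centralizer $\mathfrak l$ and $\langle\lambda,\xi(x)\rangle\neq0$. Let $E'$ be the modification of $E$ by $t^\lambda$.

Add a level structure away from $x$, deep enough that $E$ and $E'$ have no infinitesimal automorphisms. Take \'etale charts $M,M'$ at these points, of common relative dimension $a$. Let $h_2:Z\to M'\times\cU$ be the Hecke scheme bounded by $\lambda$, and $z$ our modification. Near $z$ we also have $h_1:Z\to M$. There $Z$ is smooth over both $M\times\cU$ and $M'\times\cU$, of some relative dimension $b$.

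Consider a modification $g$ of $E$ at $x$, of type $\lambda$. By Serre duality, $h_1^*\xi$ has the form $h_2^*\theta$ at $g$ exactly when $\xi$ remains regular on the modified bundle. The scheme of such $g$ contains $z$. Its tangent space at $z$ is the kernel of $\ad\,\xi$ on
$$\fg[[t]]/(\fg[[t]]\cap{\rm Ad}(t^\lambda)\fg[[t]]).$$
This kernel is zero, because $\ad\,\xi$ is invertible on $(\fg/{\mathfrak l})[[t]]$. Write $h_1^*\xi=h_2^*\theta_0$ at $z$. Moving $x$ by $\epsilon$ multiplies $t^\lambda$ by $1-\epsilon\lambda/t$. So the component of $\theta_0$ along $\cU$ is $\pm\langle\lambda,\xi(x)\rangle$, which is nonzero.

\step{Step 2: an integral that vanishes} Let $D$ be the open unit disc. Identify the tube of $z$ with $D^a\times D^b\times D$, with coordinates $(y,g,x)$ such that $h_1=y$. Identify the tube of $h_2(z)$ with $D^{a+1}$. Lift $\xi$ and $\theta_0$ to $O$. Let $\Theta=D^b\times(\theta_0+D^{a+1})$, with coordinates $(g_0,\theta)$. On $\Omega=\Theta\times h_2^{-1}(D^{a+1})$ consider
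$$A=h_1^*\cF\otimes{\rm IC}_\lambda\otimes\cL\bigl(\theta\cdot(h_2-h_2(0,g_0,0))/s\bigr).$$
Here we have chosen lattices in all sheaves and reduced mod $\ell^j$.

The sheaf $\cL(cx)$ is trivial on $D$ if $|c|\leq1$, while $\RG_c(D,\cL(cx))=0$ if $|c|>1$. Pushing $A$ forward by $h_2$ replaces its first two factors by $\cF\boxtimes V_\sigma$, up to an isogeny independent of $j$. The sheaf $V_\sigma$ is constant on the residue disc of $x$, and the last component of $\theta$ is a unit. Integrating over $x$, we find that $\RG_c(\Omega,A)$ is killed by a power of $\ell$ independent of $j$.

\step{Step 3: a direct summand} Let $\Omega^\circ=\Theta\times\,]z[$, an open subset of $\Omega$, and put $v=(y,g-g_0,x)$. On $\Omega^\circ$ the phase is $\eta\cdot v/s$, where $\eta$ is a vector of integral power series in $(v,g_0,\theta)$ that equals $h_2^*\theta$ for $v=0$. By step 1, the reduction of $(g_0,\theta)\mapsto\eta$ has a reduced isolated point over $(\xi,0,0)$. Source and target have the same dimension, so this map is \'etale there. Thus $(v,\eta)$ are coordinates on the polydisc $\Omega^\circ$.

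Integration over $\eta$ gives, up to shift and twist, the complex $h_1^*\cF\otimes\cL(\xi\cdot y/s)$ supported on $|v|\leq|s|$. The subset $\Omega_s=\{|v|\leq|s|\}$ is proper over $\Theta$, so it is closed in $\Omega$. The composite
$$\RG_c(\Omega^\circ,A)\to\RG_c(\Omega,A)\to\RG_c(\Omega_s,A)$$
is therefore an isomorphism. Closed discs are acyclic, so by (\ref{tube}) the last term is a shift of $\RG(V,\Psi_s\cF\otimes\cL(\xi))$ mod $\ell^j$. By step 2 it is killed by a fixed power of $\ell$, and the proposition follows. \fin

\subsection{Proof of the specialization theorem}

\step{Step 1: a chart} Put $M_i=H^1(\cY,\omega^i)\otimes\fg_i$ for $i\leq1$. These are free modules whose formation commutes with base change, and $M_1=M^+$. Take a smooth chart $M^0$ of $\Bun_T$ at $E_0$ with tangent space $M_0$. For $i\neq0$, represent a basis of $H^1(\omega^i)$ by polar parts along sections of $\cU$. Regluing by the corresponding ordered products of root elements defines a map from $M^+\times M^0\times\prod_{i<0}M_i$ to $\Bun$.

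This map is invariant under $T$ and induces the identity on $H^1(\ad E_0)$. Its smooth locus $M$ is open and $T$-stable, so it contains $M^+$. We apply 1.2 to $M$, and write $V=M^+\times V'$.

\step{Step 2: the Fourier transform of $\Psi_s\cF$} The smooth group scheme $\Aut(E_0)$ of automorphisms of the $G$-bundle is open in the fibre of $M\times_\Bun M$ over $0$, for either projection, since the dimensions agree. Dilate along it and apply smooth base change. We find that $\Psi_s\cF$ is equivariant for the linear action of $\Aut(E_0)$ on $V$.

Consider the open set of $V^*$ where all coordinates dual to $M^+$ are nonzero. By Kostant's theorem, its nilpotent elements form the single orbit of $f$ under $T\ltimes N_0$, where $N_0$ is the group of sections of the twist of $N$ by $E_0$. By 1.2, the Fourier transform of $\Psi_s\cF$ vanishes on the rest of this open set.

Nearby cycles and the Fourier transform are perverse exact. So the vanishing passes to the perverse cohomology sheaves of $\cF$. It then passes to torsion-free perverse lattices in them, and to their reductions mod $\ell$. It suffices to prove that
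$$\Wh(\Psi\cF)\to\Wh(\Psi(\cF|_{M^+}))$$
is an isomorphism for these reductions. Indeed, the target is $\Wh(\cF)$: the $T$-equivariant complex $\cF|_{M^+}$ is built from constant sheaves on coordinate subspaces. From now on the coefficients are finite.

\step{Step 3: contraction} Let $\cG$ be the direct image on $V'$ of $\Psi_s\cF\otimes\cL(f)$. The direct images with and without supports agree, because $f$ lies in the open $T$-orbit of $(M^+)^*$. The same holds after restriction to $M^+$.

By step 2, the Fourier transform of $\cG$ is a constant complex on the closed set $N_0f-f$. This set is stable under the action of ${\mathbb G}_m$ with weight $1-i$ on $M_i$. So $\cG$ is equivariant for a contracting action, and $\RG(V',\cG)=\cG_0$. In other words,
\begin{equation}\label{contr}
\RG(V,\Psi_s\cF\otimes\cL(f))\xrightarrow{\sim}\RG(M^+,\Psi_s\cF\otimes\cL(f)).
\end{equation}

\step{Step 4: varying the radius} For $0\leq\varrho<1$, let $B(\varrho)$ be the polydisc defined by $|m_1|\leq1$ and $|m_i|\leq\varrho^{1-i}$ for $i\leq0$. For $0<\varrho\leq1$, let $B^\circ(\varrho)$ be the union of the $B(\varrho')$ with $\varrho'<\varrho$. We take cohomology with coefficients in $\cF\otimes\cL(f)$.

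The element $\rho^\vee(s)$ maps $B(|s|)$ onto the polydisc of radius $|s|$ and preserves $\cF$. So (\ref{tube}) and (\ref{contr}) say that $\RG(B(\varrho))\to\RG(B^\circ(\varrho))$ is an isomorphism for $0<\varrho<1$. On the other hand, by compactness, $\RG(B(\varrho))$ is the direct limit of the $\RG(B(\varrho'))$ for $\varrho'>\varrho$. By \cite[Proposition 1.12.6]{KS}, all the restriction maps are isomorphisms. In particular $\RG(B^\circ(1))\simeq\RG(B(0))$. By (\ref{tube}), this is the map of step 2. \fin

\section{The lower bound}

\subsection{Two degenerations}

\begin{proposition}
Let $\sigma$ be an elliptic parameter of $F$. There is an admissible curve $Y_0$ over $\FF_q$, finite over $X$ and having $X$ as a component, such that the pullback of $\sigma$ to a dense open subset of $Y_0\otimes\overline\FF_q$ is realized for the Frobenius automorphism.
\end{proposition}

\dem Let $S$ consist of the ramified places and three unramified places $x_0,x_1,x_2$, with $x_1$ and $x_2$ of coprime degrees. For $x\in S$, choose a separable totally ramified extension $E_x/F_x$ over which inertia is unipotent. We may take these of a common degree $n$. Let $\varpi_x$ be a uniformizer of $E_x$. Over $E_x$, the parameter is given by a nilpotent $N_x$ and by the image $\Phi_x$ of a Frobenius fixing $\varpi_x^{1/\ell^\infty}$.

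Choose a positive integer $m$, prime to $p$ and close to $-1$ in $\ZZ_\ell$. Then some power $g_x\in\Phi_x^{\hat\ZZ}$ satisfies ${\rm Ad}(g_x)N_x=-mN_x$. At the three extra places $N_x=0$, and we take $g_{x_0}=1$, $g_{x_1}=\Phi_{x_1}$, $g_{x_2}=\Phi_{x_2}$.

Let $L$ be a sufficiently ample line bundle on $X$. Choose $a_i\in H^0(L^{mi})$ such that $z^n+\sum a_iz^{n-i}$ is close, at each $x\in S$, to the minimal polynomial of $\varpi_x$. Choose distinct nonzero $c_1,\dots,c_n\in H^0(L^m)$ vanishing to high order on $S$. Over $\FF_q[[\pi]]$, define a curve in the total space of $L\oplus L^m$ by
$$\prod_{j=1}^n(z-c_j)+\sum_{i=1}^n\pi^{mi}a_iz^{n-i}=0,\qquad y(y^m-z)=0.$$
It is a complete intersection, finite and flat over $X\otimes\FF_q[[\pi]]$. Both fibres are generically \'etale over $X$, hence reduced. They are connected, and their dualizing sheaves are ample by adjunction. The special fibre $Y_0$ contains $X$ as the component $y=0$, $z=c_1$.

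The generic fibre $Y_1$ is the union of $Y'=\{y=0\}$ and $Y''=\{y^m=z\}$. By Krasner's lemma, $Y'$ has a single branch over $x\in S$. This branch comes from $E_x$ and has parameter $z/\pi^m\equiv\varpi_x$. The branch of $Y''$ has as parameter its $m$-th root $y/\pi$, and the two branches meet in a node. In particular $Y'$ and $Y''$ are geometrically irreducible. The pullback of $\sigma$ has local data $(N_x,\Phi_x)$ on the first branch and $(mN_x,\Phi_x)$ on the second. The element $g_x$ identifies them after reversing the orientation of one branch.

A geometrically reduced curve that is locally a complete intersection can be smoothed, with prescribed local equations at its nodes. Choose a smoothing of $Y_1$ over $\FF_q((\pi))[[\epsilon]]$ in which the nodes over $S$ have equation $uv=\epsilon$, where $u,v$ lift the two branch parameters. Let $Y_2$ be its geometric generic fibre. Glue the finite quotients of $\sigma$ at these nodes by the $g_x$. We obtain tame admissible covers, which lift uniquely once roots of $\epsilon$ are adjoined. The lifts define an everywhere unramified local system $\sigma_2$ on $Y_2$. Since $g_x$ commutes with $\Phi_x$, uniqueness makes $\sigma_2$ equivariant for a lift of Frobenius fixing $\epsilon^{1/\ell^\infty}$.

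The monodromy of $\sigma_2$ contains the geometric monodromy of $\sigma$, because $X$ is a component of $Y_0$. The loops through the nodes over $x_0,x_1,x_2$ add elements of degrees $\deg x_1$ and $\deg x_2$. So it is the whole image of $\sigma$, and $\sigma_2$ is irreducible. By Proposition 2 of 1.1, $(Y_2,\sigma_2)$ is realized. Now apply Theorem 3 of 1.1 twice, first to pass from $Y_2$ to $Y_1$ and then from $Y_1$ to $Y_0$. \fin

\subsection{From eigensheaves to cusp forms}

\begin{lemma}
Let $\cF$ be a Frobenius-equivariant eigensheaf for $\sigma$ on the stack ${\mathcal B}$ of $G$-bundles on $X$ with a level structure. Integration against its trace function is a linear form on compactly supported functions, and the excursion operators act on this form through $\sigma$.
\end{lemma}

\dem For a kernel $\cK$ on ${\mathcal B}\times{\mathcal B}$, let $\Tr(\cK)$ be the compactly supported cohomology of its restriction to the diagonal. A morphism $a:\cK\star\cF\to\cF$ is the same as a morphism $\cK\to{\mathbb D}\cF\boxtimes\cF$. The pairing of ${\mathbb D}\cF$ with $\cF$ therefore gives a linear form $t(a)$ on $\Tr(\cK)$. For two kernels, the cyclic isomorphism $\Tr(\cK_1\cK_2)=\Tr(\cK_2\cK_1)$ identifies $t(a_1a_2)$ with $t(a_2a_1)$. Indeed, both factor through the same map to $\RG_c({\mathbb D}\cF\otimes\cF)^{\otimes2}$.

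Apply this over $U^I$ to the Hecke kernel composed with Frobenius. We obtain morphisms from the cohomology sheaves of shtukas to $V_\sigma$, functorial in $V$ and compatible with fusion. A partial Frobenius is the cyclic isomorphism, followed by the commutation of one Hecke kernel with Frobenius. The eigen-isomorphisms are Frobenius-equivariant, so our morphisms commute with the partial Frobenius maps. By Drinfeld's lemma in the form of \cite{Xu}, they commute with the $I$-th power of the Weil group. They thus intertwine the three constituents of an excursion operator. For $I=\emptyset$, the morphism is integration against the trace function. \fin

\begin{theorem}
For every elliptic $\sigma$, the space $H_\sigma$ contains a globally generic representation. In particular $\ex(\sigma)\geq0$, with equality only if $m(\sigma)=1$.
\end{theorem}

\dem Take the eigensheaf of 2.1. Its trace function is an automorphic function on the product of the adelic groups of the components of $Y_0$. The trace of Frobenius on the line $\Wh(\cF)$ is nonzero. Up to a nonzero constant, this trace is a Whittaker integral of the function. The character is given by the residues of a rational generator of $\omega$, so it is generic on each component.

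By Fubini, we can fix rational bundles with level structure on the other components so that the resulting function on $G(F)\backslash G(\bA)$ has a nonzero Whittaker coefficient. This function is the trace of a pullback of $\cF$, which is an eigensheaf over an open subset of $X$. By Lemma 1 and (A), it is a cusp form in the summand dual to $H_\sigma$. Duality permutes the elliptic summands, so the theorem follows. \fin

\begin{corollary}
If $\sigma$ is elliptic and everywhere unramified, then $m(\sigma)=1$, and the spherical vectors of $H_\sigma$ form a line. An automorphism of $F$ of finite order that fixes $\sigma$ acts trivially on this line.
\end{corollary}

\dem The first assertion follows from the theorem, (B) and (C). For the second, take an invariant additive character. The spherical Whittaker function is nonzero at the coset given by the conductor, and this coset is invariant. \fin

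\section{The base change identity}

\subsection{Statement}

Let $n$ be a prime and $n^{k-1}$ the largest power of $n$ dividing $|W|$. Let $\tilde F/F$ be cyclic of degree $n^k$. Let $F'$ be its subfield of degree $n$, and $\tau$ a generator of the Galois group.

\begin{theorem}
Let $\sigma$ be elliptic, with $n\nmid e(\sigma)$, and suppose that its monodromy group does not change over $\tilde F$. Then $\ex(\sigma)\leq\ex(\sigma|_{F'})$.
\end{theorem}

We compare a trace over $F$ with a twisted trace over $F'$. The field $\tilde F$ serves to kill the obstruction that would otherwise call for stabilization. Let $S$ be the set of places where $\sigma$ or $\tilde F$ ramifies.

\subsection{Test functions at the ramified places}

Fix $v\in S$, a uniformizer $\varpi$, and a character $\psi$ of $F_v$ of conductor $\cO_v$. Put $E=F'\otimes F_v$.

If $n\neq p$, let $\Lambda=\cO_E$ and $\theta=1/n$. If $n=p$, let $\theta$ generate a self-dual normal basis \cite{BL}, with its sign chosen so that $\Tr\,\theta=1$, and let $\Lambda=\cO_v[\tau]\theta$. In both cases, $\Lambda$ and its dual $\Lambda^\vee$ for the trace form satisfy
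$$\Lambda=\cO_v\theta+(\tau-1)\Lambda,\qquad\Lambda^\tau=\cO_v.$$

Let $\log:G\to\fg$ be the orthogonal projection of ${\rm Ad}(g)$ on $\ad\,\fg$. It is equivariant and \'etale at $1$, and $\log(g^{-1})=-\log g$. Write $\exp$ for its local inverse. Then $\log(\exp X\exp Y)=X+Y+\frac12[X,Y]$ up to terms of order three. For large $m$, put
$$K'_m=\exp\varpi^m\Bigl(\bigoplus_{i\geq1}\fg_i\otimes\Lambda\oplus\bigoplus_{i\leq0}\fg_i\otimes\Lambda^\vee\Bigr),\qquad
\psi'_m(g)=\psi(\varpi^{-2m}\Tr f(\log g)).$$
This is a $\tau$-stable compact open subgroup of $G(E)$. The function $\psi'_m$ is a $\tau$-invariant character, because $f([X,Y])$ pairs $\fg_i$ with $\fg_{1-i}$. Define $K_m=(K'_m)^\tau$ and $\psi_m$ in the same way from the lattice $\cO_v\subset F_v$. The next lemma is Rodier's approximation \cite{Ro} for these lattices.

\begin{lemma}
Let $\pi$ be a smooth representation of $G(E)$. For large $m$, the $(K'_m,\psi'_m)$-isotypic subspace has dimension at most that of the Whittaker coinvariants of $\pi$, and its dimension tends to the latter. The same holds for $G(F_v)$.
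\end{lemma}

\dem Conjugate $K'_m$ by $\rho^\vee(\varpi^{-2m})$. We get groups $J_m=J_m^+J_m^-$, where the $J_m^+$ increase and exhaust $N(E)$, while the $J_m^-$ decrease to $1$ in the opposite Borel subgroup. The character is a fixed generic character on $J_m^+$ and is trivial on $J_m^-$. Let $\epsilon_m$ be the corresponding idempotent. If $w$ is fixed by $J^-_m$, then $\epsilon_mw$ is its twisted average over $J_m^+$, so it has the same image as $w$ in the coinvariants. This gives surjectivity in the limit.

An element $u\in J^+_{m+1}$ normalizes $J_m$. Before conjugation, it changes the character by $\exp X\mapsto\psi(\varpi^{-2m}\Tr f([\log u,X]))$. The map $\fg_i\to\fg_{1-i}^*$ given by $f$ is split injective over $\cO_v$ for $i\geq1$. So this change is trivial only if $u\in J_m^+$. Hence $\epsilon_m\epsilon_{m+1}\epsilon_m$ is a nonzero multiple of $\epsilon_m$. A nonzero vector of $\epsilon_m\pi$ therefore survives all the averages over the $J^+_{m'}$, and its image in the coinvariants is nonzero. \fin

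For $X\in\varpi^m\fg(\cO_v)$ put
$$\delta(X)=\exp(\theta X),\qquad\gamma(X)=\prod_i\exp(\tau^i(\theta)X).$$
The factors commute, so $\gamma(X)$ is the norm of $\delta(X)$ and lies in $G(F_v)$.

\begin{lemma}
For large $m$ the following hold.
\begin{enumerate}
\item The map $\gamma$ is a bijection onto $K_m$, and $\psi_m(\gamma(X))=\psi'_m(\delta(X))$.
\item Every element of $K'_m$ is $\tau$-conjugate in $K'_m$ to some $\delta(X)$.
\item If $\gamma(X)$ is strongly regular and $g\in G(\overline F_v)$ conjugates it to $\gamma(X')$, then $g$ conjugates $X$ to $X'$.
\end{enumerate}
\end{lemma}

\dem We have $\log\gamma(X)=X$ up to order three, which gives (1). The map $(Y,X)\mapsto\exp(Y)^{-1}\delta(X)\tau(\exp Y)$ has linear part $(\tau-1)Y+\theta X$. This is surjective on lattices, so (2) follows from Hensel's lemma. In (3), $X$ and the transform of $X'$ are small elements of the same Cartan subalgebra. On such elements $\gamma$ is injective. \fin

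\subsection{Comparison of orbital integrals}

Fix a strongly regular class $c\in(G/\!/G)(F)$. It determines an $F$-torus $T_c$ and an element $\gamma\in T_c(F)$. For $K=F$ or $F_v$, put $K'=K\otimes_FF'$, and consider three groupoids:
\begin{itemize}
\item $\cC(K)$: $G$-torsors over $K$ with an automorphism of class $c$;
\item $\cC'(K)$: $G$-torsors over $K'$ with a $\tau$-linear automorphism whose $n$-th power has class $c$;
\item $\cG(K)$: $T_c$-torsors over $K'$ with a $\tau$-linear automorphism whose $n$-th power is $\gamma$.
\end{itemize}
These are the sections of three gerbes banded by $T_c$. An object $P$ of $\cG(K)$ defines an equivalence $Q\mapsto P\times^{T_c}Q$ from $\cC(K)$ to $\cC'(K)$. We regard orbital integrals as functions on $\cC(F_v)$, and twisted orbital integrals as functions on $\cC'(F_v)$. They are zero when the $G$-torsor is not trivial.

Let $\tilde\cG$ be the analogue of $\cG$ for $\tilde F$. The norm of torsors from $\tilde F$ to $F'$ is a morphism $\tilde\cG\to\cG$, which acts on the band by the power $n^{k-1}$.

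We use the following pairs of test functions $(\phi_v,\phi'_v)$.
\begin{itemize}
\item If $v\in S$, they are the idempotents of $(K_m,\psi_m)$ and $(K'_m,\psi'_m)$.
\item If $v\notin S$ splits completely in $\tilde F$, then $\phi'_v=\phi_1\otimes\dots\otimes\phi_n$ is arbitrary and $\phi_v={\bf b}(\phi'_v)=\phi_1*\dots*\phi_n$.
\item At the other places they are the units of the spherical algebras.
\end{itemize}

\begin{lemma}
At each place, either the integrals of $\phi_v$ and $\phi'_v$ all vanish on the class $c$, or there is $\tilde P_v\in\tilde\cG(F_v)$ whose image $P_v\in\cG(F_v)$ takes the integrals of $\phi_v$ to those of $\phi'_v$. The norm of $\tilde P_v$ down to $F_v$ is a torsor whose order is a power of $n$. For almost all $v$, $\tilde P_v$ is integral.
\end{lemma}

\dem At a split place, take the trivial torsor with the automorphism $(\gamma,1,\dots,1)\tau$.

Let $v\in S$. By Lemma 2 of 3.2, both sides vanish unless $c$ contains some $\gamma(X)$. In that case let $P_v$ be the trivial torsor with the automorphism $\delta(X)\tau$. By part (3) of that lemma, it does not depend on $X$. If $n=p$ then $\tilde F=F'$. If $n\neq p$ then $\delta(X)$ is a rational pro-$p$ element, and its $n^{k-1}$-th root defines $\tilde P_v$.

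Suppose that $g\in G(E)$ satisfies $g^{-1}\delta(X)\tau(g)=\delta(X')$. By (3), $g$ conjugates $X$ to $X'$, hence $\delta(X)$ to $\delta(X')$, so $\tau(g)=g$. With (1) and (2), this gives a bijection between the cosets that contribute to the two integrals, and the bijection preserves the characters.

At the other places we use Kottwitz's argument \cite{Ko}. Both sides vanish unless $\gamma$ is compact, and then $\gamma$ defines a homomorphism $\hat\ZZ\to T_c(F_v)$. Over the residue field, form the gerbe defined like $\tilde\cG$, with $(\hat\ZZ,1)$ in place of $(T_c,\gamma)$. It has an object, since finite fields have cohomological dimension one. On the part prime to $n$, we choose the trivial torsor with the translation $n^{-k}$. Let $\tilde P_v$ be the image of this object, formed over the completed maximal unramified extension. Twisting by the norm of this $\hat\ZZ$-torsor is an equivalence between $G$-torsors over $\cO_v$ with an automorphism and $G$-torsors over the integers of $F'\otimes F_v$ with a $\tau$-linear automorphism. The inverse untwists by means of the $n$-th power, and then descends. So the lattices counted by the two integrals correspond. \fin

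\begin{proposition}
Suppose that $T_c$ is anisotropic. Then $c$ makes the same contribution to the trace formula for $\bigotimes\phi_v$ as to the twisted trace formula for $\bigotimes\phi'_v$.
\end{proposition}

\dem We may assume that all the $\tilde P_v$ exist. The obstruction to their coming from a global object is an element $\tilde o$ of
$$H^1(F,T_c(\overline\bA)/T_c(F^{sep}))=(X_*(T_c)_{\Gal})_{\rm tors}.$$
This group is killed by $|W|$. The element $n^k\tilde o$ is the sum of the classes of the local norm torsors, so the order of $\tilde o$ is a power of $n$. The obstruction for the $P_v$ is $n^{k-1}\tilde o$, which is therefore zero.

We obtain an equivalence $\cC(F)\simeq\cC'(F)$ that preserves all local integrals. By the Hasse principle for $G$ over $F$ and over $F'$, an object with nonzero integrals has trivial $G$-torsor. Both contributions are thus ${\rm vol}(T_c(F)\backslash T_c(\bA))$ times the same sum. \fin

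\subsection{Proof of the theorem}

Choose $v_0\notin S$, completely split in $\tilde F$, and put Iwahori level there. Let $\TT$ be the spherical Hecke algebra at the other completely split places outside $S$, and $\TT'$ the algebra at the places of $F'$ above them. Let $\fm$ be the maximal ideal of $\sigma$, and $\fm'={\bf b}^{-1}(\fm)$.

By Chebotarev, a parameter belongs to $\fm$ or $\fm'$ if and only if its restriction to $\tilde F$ is that of a twin $\iota\circ\sigma$. Such a parameter differs from $\iota\circ\sigma$ by a homomorphism from a cyclic $n$-group to $S_{\iota\circ\sigma}$. Since $n\nmid e(\sigma)$, this homomorphism is central. The order of $Z(\hG)$ divides $|W|$. So the number $\nu$ of central twists is the same over $F$ and over $F'$.

By (A), there is $z\in\TT'$ such that $z$ and ${\bf b}(z)$ are the projectors onto the localizations at $\fm'$ and $\fm$. Composed with them, our operators have image in the cusp forms. Their traces are then the integrals of their kernels over the diagonal.

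At $v_0$ we use a regular function in the sense of Flicker \cite{Fl}. Let $\phi_\mu$ be the characteristic function of the Iwahori double coset of $\varpi^\mu$, with $\mu$ dominant and regular. On $F'$ take its tensor product with $n-1$ Iwahori units. Every contributing class is then conjugate at $v_0$ to an element of $T(\cO_{v_0})\varpi^\mu$, hence is strongly regular.

If $T_c$ were isotropic, the sum of the roots in the radical of some proper parabolic would be a rational character of $T_c$. The product formula would bound its pairing with a $W$-conjugate of $\mu$, in terms of the other test functions. We take for $\mu$ a large multiple of a cocharacter orthogonal to none of these finitely many characters. Then only anisotropic classes contribute, and by 3.3 the two traces are equal.

By (B), all the local components at $v_0$ are one unramified principal series $\pi_0$. The trace of $\phi_\mu$ on $\pi_0$ is, up to a nonzero factor, a sum of $|W|$ exponentials in $\mu$. So we can choose the multiple to make it nonzero. By the lemma of Saito--Shintani \cite[3.3]{Ng}, the same factor occurs in the twisted trace. After cancelling it we obtain the identity
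$$\dim V_m=\Tr(\tau,V'_m).$$
Here $V_m$ and $V'_m$ are the localized spaces of forms that are spherical outside $S$ and of types $\psi_m$ and $\psi'_m$ at $S$.

In particular $\dim V_m\leq\dim V'_m$. Let $m$ tend to infinity, and apply Lemma 1 of 3.2 together with (B). The sum of the generic multiplicities for $\fm$ is then at most the sum for $\fm'$. Subtracting the common number of parameters gives $\nu\,\ex(\sigma)\leq\nu\,\ex(\sigma|_{F'})$. \fin

\section{Unipotent monodromy}

\subsection{Reductions}

\begin{theorem}
If $\sigma$ is elliptic and inertia acts unipotently at every place, then $\ex(\sigma)=0$.
\end{theorem}

Let $S$ be the set of ramified places, and put $K=r|S|$. By Drinfeld's theorem \cite{Dr}, $\sigma$ has a companion for every $\ell\neq p$, with the same monodromy group. Inertia remains unipotent. The number $\ex(\sigma)$ is unchanged, because Hecke eigenspaces are defined over $\overline{\mathbb Q}$. For almost all $\ell$, the irreducible constituents of $\ad\,\sigma$ remain irreducible mod $\ell$ \cite{Dr,BGP}.

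Take a large prime $d$, and a prime $\ell$ modulo which $q$ has order $d$. Then $\ell>d$. We may assume that $d>\dim G$, that $d$ and $\ell$ do not divide $e(\sigma)|W|$, and that
\begin{equation}\label{noeis}
\ad\,\sigma\bmod\ell\ \mbox{ has no trivial or cyclotomic constituent.}
\end{equation}

Use the Grunwald--Wang theorem to make a cyclic extension of degree $d$, followed by $K$ cyclic extensions of degree $\ell$. Take them inert at $S$, and linearly disjoint from the field cut out by $\sigma$ mod $\ell$, by $\mu_\ell$ and by the component group of the monodromy. By 3.1 and 2.2, it suffices to prove the theorem over the top field. So we assume in addition that $q_v\equiv1\bmod\ell^K$ for $v\in S$.

Since $\ell\nmid q-1$, class field theory gives a cyclic $\ell$-extension, unramified outside $S$, with inertia of order $\ell^K$ at each $v\in S$. For $n=1,\ell,\dots,\ell^K$, it has a subfield $F_n$ with inertia of order $n$ at each $v\in S$. Property (\ref{noeis}) persists over these fields, because an $\ell$-group has invariants in every nonzero representation mod $\ell$.

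Let $\cO$ be a large ring of $\ell$-adic integers. Let $\fm$ be the maximal ideal defined by $\sigma$ mod $\ell$ in the Hecke algebra over $\cO$ at the places that split completely in the extension. By (\ref{noeis}), all parameters of $F$ or of $F_n$ belonging to $\fm$ are elliptic, so (A) applies. Let $a(n)$ be the number of parameters of $F$ that belong to $\fm$ and become everywhere unramified over $F_n$. We compute $a(n)$ in two ways.

For $n$ prime to $|W|$, the permutation representation $\Pi_n$ of $W$ on $X_*(T)/n$ has character $w\mapsto n^{\dim{\mathfrak t}^w}$. So does the permutation representation on the $n$-torsion $\hat T[n]$. The stabilizers are parabolic subgroups of $W$; see \cite{So}. This character is a polynomial in $n$ of degree $r$, and
$$\Pi_{-1}=(-1)^r\,{\rm sgn}.$$

\subsection{The automorphic count}

Let $\Sigma$ be the set of parameters belonging to $\fm$ that are unramified outside $S$ and have unipotent inertia at $S$.

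\begin{proposition}
There is a polynomial $P$ of degree at most $K$ such that $a(n)=P(n)$ for $n=1,\ell,\dots,\ell^K$, and $P(-1)=(-1)^K\sum_{\sigma'\in\Sigma}m(\sigma')$.
\end{proposition}

\dem Let $\tau$ generate $\Gamma=\Gal(F_n/F)$. Let $M_n$ be the localization at $\fm$ of the $\cO$-valued everywhere unramified functions for $F_n$. By Corollary 3 of 2.2, $\Tr(\tau,M_n)$ is the number of $\Gamma$-invariant unramified parameters belonging to $\fm$. Their centralizers have order prime to $\ell$, since an element of order $\ell$ has a proper Levi subgroup as centralizer. So each extends uniquely to $F$, and $\Tr(\tau,M_n)=a(n)$.

We now use Smith theory, as in \cite{TV,Fe}. The module $M_n$ is a summand of a permutation module of the $\ell$-group $\Gamma$. Hence $\Tr(\tau,M_n)$ is the dimension of its Brauer quotient, which is a summand of the functions mod $\ell$ on the $\Gamma$-fixed bundles. On these functions, the norm of a Hecke operator $t$ acts as a Frobenius twist of ${\bf b}(t)$. Take $t$ such that $t$ and ${\bf b}(t)$ are the projectors of (A). We see that the summand is the localization at a Frobenius twist of $\fm$. The twist does not affect dimensions.

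No bundle has an automorphism of order $\ell$. Indeed, its characteristic polynomial on $\fg$ would have constant coefficients, whereas $d>\dim G$. By Schur--Zassenhaus, fixed isomorphism classes are therefore the same as classes of $\Gamma$-equivariant bundles. An equivariant bundle has a local type $\theta_v\in(X_*(T)/n)/W$ at each $v\in S$. By Lang's theorem and the Hasse principle, the bundles of given types form the double coset space over $F$ whose level at $v$ is the parahoric subgroup of the point $\theta_v/n$.

As $n$ is prime to $|W|$, a translation conjugates the Weyl group of this parahoric to the stabilizer $W_{\theta_v}$. So it is associate to a parahoric contained in $G(\cO_v)$, and the two have invariants of the same dimension. Let $M$ be the localized space of Iwahori level at $S$, viewed as a representation of $W^S$ through the finite Hecke algebras. We have shown that
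$$a(n)=\langle\Pi_n^{\boxtimes S},M\rangle.$$
The right side is a polynomial $P(n)$. Its value at $-1$ is $(-1)^K$ times the multiplicity of the sign character. For a representation with Iwahori-fixed vectors, that multiplicity is the dimension of the Whittaker coinvariants \cite{BaM}. We conclude by (B). \fin

\subsection{The Galois count}

\begin{proposition}
There is a polynomial $Q$ of degree at most $K$ such that $a(n)=Q(n)$ for $n=1,\ell,\dots,\ell^K$, and $Q(-1)=(-1)^K|\Sigma|$.
\end{proposition}

\dem We compare local conditions that agree mod $\ell$, as in Taylor's method \cite{Ta}, but we only keep track of Euler characteristics.

\step{Step 1: conservation of number} Let $\cX_v$ be the stack over $\cO$ of pairs $(\Phi,u)\in\hG^2$ with $\Phi u\Phi^{-1}=u^{q_v}$, modulo conjugation. It is a flat local complete intersection of relative dimension zero \cite{DHKM}.

Only finitely many tame parameters of $X-S$ belong to $\fm$, by \cite{LL}. Their reductions $\bar\sigma$ are irreducible by (\ref{noeis}). So their centralizers $\bar S$ are finite \'etale and contain no nontrivial unipotent element; thus $\ell\nmid|\bar S|$. Let $R$ be the deformation ring of $\bar\sigma$ on $X-S$, and $\cX$ the disjoint union of the stacks $[{\rm Spec}\,R/\bar S]$.

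The ring $R$ is finite over $\cO$, by de Jong's argument \cite[\S5]{BHKT}. Indeed, a deformation over a power series ring in characteristic $\ell$ has finite geometric image \cite{Ga}. A power of Frobenius then centralizes the image. The centralizer is finite, so the image is finite and the pseudocharacter is constant.

The relative tangent complex of $\cX\to\prod_{v\in S}\cX_v$ is $\RG_c(X-S,\ad)[1]$. It has Euler characteristic zero, and $H^3_c$ vanishes by (\ref{noeis}) and duality. So this morphism is locally presented by as many equations as variables. The finiteness of $R$ forces these equations to form a regular sequence. The morphism therefore has finite Tor-dimension.

It follows that, for a bounded coherent complex $\cE$ on $\prod\cX_v$, the complex $\RG(\cX,\cE)$ is perfect over $\cO$. Its Euler characteristic $\chi(\cE)$ depends only on the derived reduction of $\cE$. By purity, each parameter $\sigma'$ is a reduced point of the generic fibre of $\cX$, and it maps to a smooth point of each $\cX_v$. Hence
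\begin{equation}\label{euler}
\chi(\cE)=\sum_{\sigma'}\frac1{|S_{\sigma'}|}\sum_{s\in S_{\sigma'}}\Tr(s,\cE_{\sigma'}).
\end{equation}

\step{Step 2: two local conditions} Let $\theta\in\hat T[n]$. Its centralizer is the Levi factor $\hat L$ of a parabolic $\hat P=\hat L\hat U$. For $\zeta\in\{\theta,1\}$, consider the stack of pairs $(\Phi,u)\in\hat P\times\zeta\hat U$ modulo $\hat P$. Impose the equation $\Phi u\Phi^{-1}u^{-q_v}=1$, with values in $\hat U$, in the derived sense. Let $\cE_{\theta,\zeta}$ be the direct image on $\cX_v$ of the resulting structure sheaf. Since $\theta$ reduces to $1$, the complexes $\cE_{\theta,\theta}$ and $\cE_{\theta,1}$ have the same reduction.

In characteristic zero, $\hat U$ acts simply transitively on $\theta\hat U$. So for $\zeta=\theta$ our stack is $[\hat L/\hat L]$, the component of $\cX_v$ on which $u$ is conjugate to $\theta$. At a smooth point, the fibre of $\cE_{\theta,\theta}$ is thus the trivial line if $u$ is conjugate to $\theta$, and zero otherwise. Summing over $\theta_v\in\hat T[n]/W$, we find
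$$a(n)=\sum_{(\theta_v)}\chi(\boxtimes_v\,\cE_{\theta_v,\theta_v})=\sum_{(\theta_v)}\chi(\boxtimes_v\,\cE_{\theta_v,1}).$$

\step{Step 3: the fibres of $\cE_{\theta,1}$} They vanish unless $u=\exp e$ is unipotent. The unipotent part of $\Phi$ commutes with $e$ and with $S_{\sigma'}$, and can be deformed to $1$ within the smooth locus. So we may suppose $\Phi$ semisimple. Let $Z_e$ be the variety of conjugates of $\hat P$ whose nilradical contains $e$. The classical fibre of our stack is $Z_e^\Phi$.

By purity, $e$ lies in the open orbit of the centralizer of $\Phi$ on the $q_v$-eigenspace of ${\rm Ad}\,\Phi$. The variety $Z_e^\Phi$ is the fibre at $e$ of an equivariant map from a smooth variety, so it is smooth. The tangent complexes of our stack and of $\cX_v$ both have class zero in $K$-theory. Hence the obstruction bundle of the derived fibre has the same equivariant class as the tangent bundle of $Z_e^\Phi$. So the fibre of $\cE_{\theta,1}$ has the character of $\sum(-1)^i\RG(Z_e^\Phi,\Omega^i)$, that is, of $H^*(Z_e^\Phi)$.

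The trace of $s$ is therefore the Euler characteristic of $Z_e^{\Phi,s}$. This is also the trace of $\Phi$ on $H^*(Z_e^s)$. As $\hG$ is simply connected, the centralizer of $s$ is connected. Let $W_s$ be its Weyl group and ${\mathcal B}_{s,e}$ its Springer fibre at $e$. The fixed locus $(\hG/\hat P)^s$ is a union of partial flag varieties of this centralizer, indexed by $W_s\backslash W/W_\theta$. By Borho--MacPherson \cite{BoM}, the cohomology of each piece of $Z_e^s$ is the sign component of $H^*({\mathcal B}_{s,e})$ for the corresponding parabolic subgroup of $W_s$. Thus
$$\sum_{\theta\in\hat T[n]/W}\Tr(s,\cE_{\theta,1})=\Tr\bigl(\Phi,\Hom_{W_s}(\Pi_n\otimes{\rm sgn},H^*({\mathcal B}_{s,e}))\bigr).$$
This is a polynomial in $n$ of degree at most $r$. The $W_s$-invariants of $H^*({\mathcal B}_{s,e})$ are the line $H^0$, so its value at $-1$ is $(-1)^r$. Formula (\ref{euler}) now gives the proposition. \fin

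\noindent{\it Proof of Theorem 1 of 4.1.} The polynomials $P$ and $Q$ agree at $K+1$ points, hence at $-1$. So $\sum_{\sigma'\in\Sigma}(m(\sigma')-1)=0$. By 2.2 every term is nonnegative, and $\Sigma$ contains the twins of $\sigma$. \fin

\section{Multiplicity one}

\subsection{End of the proof}

Let $\sigma$ satisfy the hypothesis of the theorem in the introduction. Local Galois groups are solvable. So each of the given local extensions is a tower of cyclic extensions of prime degrees $n\nmid e(\sigma)$.

For each step, let $k$ be as in 3.1. An unramified step embeds in a cyclic extension of degree $n^k$. For a step of degree $p$ we have $k=1$. For a tamely ramified step, $n$ divides $q_v-1$. We first insert unramified steps of degree $n$ until $n^k$ divides $q_v-1$, and the step then embeds in a cyclic extension of degree $n^k$.

We treat the ramified places of $F$ one after another. At each step, the Grunwald--Wang theorem provides a global cyclic extension of degree $n^k$ with the required completions above the place being treated. We ask that it split at the other ramified places, and at enough further places to preserve the monodromy group.

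After finitely many steps we reach a field $F''$ over which inertia is everywhere unipotent. By 2.2, 3.1 and 4.1,
$$0\leq\ex(\sigma)\leq\ex(\sigma|_{F''})=0.$$
So $m(\sigma)=1$. By 2.2, the generic summand $\pi_\sigma$ of $H_\sigma$ is globally generic. \fin

\subsection{Application to shtukas}

Ng\^o \cite[2.2]{Ng} is guided by Langlands's conjectural description of the cohomology of shtukas. We obtain its generic non-endoscopic part for $G$, with the multiplicity determined.

\begin{corollary}
The map $\sigma\mapsto\pi_\sigma$ is a bijection from the elliptic parameters with $e(\sigma)=1$ to the irreducible generic subrepresentations of the corresponding spaces $H_\sigma$. Let $V$ be a representation of $\hG^I$ trivial on the diagonal centre. For such a $\sigma$, the generic part of the $\sigma$-component of the middle cuspidal cohomology of shtukas attached to $V$ is $\pi_\sigma\otimes V_\sigma$, as a representation of $G(\bA)\times\Gal(F^{sep}/F)^I$.
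\end{corollary}

\dem The first assertion is the theorem. Since $S_\sigma=Z(\hG)$, the $\sigma$-component of the cohomology is $H_\sigma\otimes V_\sigma$, by Lafforgue--Zhu \cite{LZ}. \fin

\end{document}
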